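# The Error Term in Siegel's Formula for Representations of Quadratic Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive definite even lattice of rank $2k$, and let $T$ be a form of rank $n$ and minimum $t$. For $n\le k-3$ and every $T$, we show that the number of representations of $T$ by $L$ equals its genus average up to a factor $1+O(t^{-(k-1)/2+\varepsilon})$. The exponent is best possible, and the estimate is in general false for $n>k$. We also obtain an explicit error term for all lattices of rank at least $2n+3$. Past $n=k$ the governing exponent changes to $k-n/2$. We construct errors of this size for primitive representations, and we prove a bound whose exponent is within $2$ of it when $k$ is large, $n\le1.01k$, and $T$ has comparable successive minima and satisfies a local condition.

## §1. Introduction and statements of results

Siegel's theorem evaluates the Fourier coefficients of the average of the theta series in a genus. Walling [18] computed the Hecke eigenvalues of this average. To count representations by one lattice, one must also know how far its theta series is from the average. In degree one Deligne's theorem [5] gives the answer. Here we treat arbitrary degree.

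Write $r(L,T)$ for the number of representations of $T$ by $L$, and $t$ for the minimum of $T$. Our main result (Theorem 3.3) is that for $n\le k-3$ and **every** $T$,
$$r(L,T)=r(\operatorname{gen}L,T)\left(1+O\big(t^{-(k-1)/2+\varepsilon}\big)\right).\tag{1.1}$$
Suppose the degree one theta series of $L$ differs from its genus average. Then the exponent in (1.1) cannot be improved, and (1.1) is false for $k<n<2k$ (Theorem 5.1). We do not decide (1.1) for the three values $n=k-2,k-1,k$.

Along the way we bound the Fourier coefficients of all Siegel modular forms of weight $k>n+1$ (Theorem 2.3). This gives an explicit error term for every lattice of rank at least $2n+3$, even or odd.

For $n>k$ a different term takes over. For even unimodular lattices with $8\mid n$ and $k+16\le n\le(4k-16)/3$, the relative error can be as large as $t^{-(k-n/2)}$, even if only primitive representations are counted (Theorem 5.2). Conversely, for large $k$ and $k-2\le n\le1.01k$, the relative error is
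$$O\big(t^{2-(k-n/2)+\varepsilon}\big)$$
provided $\det T\ll t^n$ and $T$ satisfies a local condition (Theorem 4.2).

We next fix notation and describe the earlier work and the method.

We identify a positive definite lattice with its Gram matrix. We write $\min T$ for the least value of the quadratic form $Q$ on $T\setminus\{0\}$, and $T^*$ for the dual lattice. Quotients by primitive sublattices carry the quotient metric. Throughout, $L$ is even of rank $2k$, $T$ has rank $n$, and
$$t=\min T,\qquad d=2k-n,\qquad \mathrm e\{*\}=\exp(\pi i\operatorname{Tr}(*)).$$
Put $\theta(L;Z)=\sum_Tr(L,T)\mathrm e\{TZ\}$. Averages over the classes $L'$ of the genus use weights proportional to $1/o(L')$ and of sum $1$, where $o(L')$ is the order of the orthogonal group. Primitive representations are counted by $r^*$. Implied constants never depend on $T$.

We use two standard consequences of Siegel's formula and the estimates for local densities [12]. If $2k\ge2n+3$, then $r(\operatorname{gen}L,T)$ is either zero or $\gg(\det T)^{(d-1)/2}$. If $d\ge3$, then $r^*(\operatorname{gen}L,T)$ is either zero or satisfies
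$$(\det T)^{(d-1)/2-\varepsilon}\ll r^*(\operatorname{gen}L,T)\ll(\det T)^{(d-1)/2+\varepsilon}.\tag{1.2}$$

Raghavan [17] proved an asymptotic formula for $2k\ge2n+3$ when $\det T\ll t^n$. Kitaoka [11] removed that restriction for $n=2$, and for $2k\ge4n+4$, where all Klingen–Eisenstein series converge; see also Böcherer and Raghavan [4]. Local-global principles were proved by Hsia, Kitaoka and Kneser [9] and by Ellenberg and Venkatesh [8]. Einsiedler, Lindenstrauss, Mohammadi and Wieser [7] obtained an asymptotic formula for $r^*$ whenever $d\ge3$, with relative error $O(t^{-1/A})$ for an unspecified $A$. Their range is much wider than ours. Our concern is the true size of the error.

In §2 we replace the divergent Klingen–Eisenstein series by a locally finite decomposition. This is a form of Arthur's truncation [2], and we prove what we need directly. Its advantage is that the terms with singular denominators, which obstruct the circle method when the successive minima of $T$ are unequal, contribute exactly zero.

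In §3 we filter the functions on the genus by degree, as Nebe and Venkov do in [15]. We estimate the parts of low degree with Siegel's formula for the orthogonal complement of $T$; compare Arakawa [1].

In §4 we obtain further cancellation from a Heisenberg subgroup. Such subgroups were used to bound Fourier coefficients and Hecke eigenvalues in [3] and [6]. The lower bounds are proved in §5, and three lemmas on lattices are collected in §6. Background on Siegel modular forms can be found in [13].

## §2. Fourier coefficients in weight greater than $n+1$

In this section $F=\sum a(T)\mathrm e\{TZ\}$ is a holomorphic modular form of degree $n$ and weight $k\in\frac12\mathbb Z$ on $\Gamma(N)$. We enlarge $N$ so that every $F|\gamma$, $\gamma\in Sp_n(\mathbb Z)$, has period $N$. We say $F$ has *rank at least $g_0$* if every $F|\gamma$ has Fourier expansion supported on matrices of rank at least $g_0$.

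Put $f(h)=(F|h)(iI)$ for $h\in Sp_n(\mathbb R)$. If $k\notin\mathbb Z$ we use the double cover, to which unipotent subgroups lift canonically. Let $Y$ denote the imaginary part of $h(iI)$, and put $\mathbf n(X)=\left(\begin{smallmatrix}I&X\\0&I\end{smallmatrix}\right)$. For a function $\beta$, let $\beta_T(h)$ be the mean of $\beta(\mathbf n(X)h)\mathrm e\{-TX\}$ over symmetric $X$ modulo $N$. Thus
$$|f_T(h)|=|a(T)|(\det Y)^{k/2}\exp(-\pi\operatorname{Tr}TY).\tag{2.1}$$

Give the row vector $v\in\mathbb Z^{2n}$ the length $|vh|$. If $h(iI)=X+iY$, the squared length of $(x,y)$ is $Y[x]+Y^{-1}[xX+y]$. The symplectic pairing of two vectors is at most the product of their lengths.

The letter $\Lambda$ will denote a primitive isotropic sublattice of $\mathbb Z^{2n}$, possibly zero. If its rank is $n-g$, we call $g$ its *degree*. Write $|\Lambda|$ for its covolume. Write $\lambda(\Lambda)$ for the shortest nonzero length in $\Lambda^\perp/\Lambda$, with $\lambda(\Lambda)=1$ if $g=0$. Since $\Lambda^\perp/\Lambda$ has covolume $1$, we have $\lambda(\Lambda)\ll1$.

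Let $U_\Lambda$ be the unipotent group fixing $\Lambda^\perp$ pointwise. Let $f_\Lambda(h)$ be the mean of $f(uh)$ over $u\in(U_\Lambda\cap\Gamma(N))\backslash U_\Lambda$. Moving $\Lambda$ to standard position by some $\gamma\in Sp_n(\mathbb Z)$ gives
$$|f_\Lambda(h)|=|\Lambda|^{-k}(\det\operatorname{Im}Z_1)^{k/2}\,\big|\Phi^{n-g}(F|\gamma)(Z_1)\big|.\tag{2.2}$$
Here $\Phi$ is Siegel's operator, and $Z_1$ is the point of degree $g$ that defines the metric on $\Lambda^\perp/\Lambda$.

For a Euclidean lattice $E$ of rank at most $n$, put $\chi(E)=1$ if every nonzero vector of $E^*$ has length at least $1$, and $\chi(E)=0$ otherwise. In particular $\chi(0)=1$. We need two properties.

* If $\chi(E)=1$, then by transference $E\otimes\mathbb Q$ is spanned by vectors of $E$ of length at most $n$.
* If $v\in E$ is primitive of length less than $1$, then $\chi(E)=\chi(E/\mathbb Zv)$. Indeed, a dual vector of length less than $1$ annihilates $v$.

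Define $R_\Lambda$ by induction on the degree, through the locally finite sums
$$f_\Lambda=\sum_{\Lambda'\supseteq\Lambda}\chi(\Lambda'/\Lambda)R_{\Lambda'}.\tag{2.3}$$
In particular $f=\sum_\Lambda\chi(\Lambda)R_\Lambda$.

**Proposition 2.1.** *Let $F$ have rank at least $g_0$.*

*(a) The functions $R_\Lambda$, $\chi(\Lambda)$ and $|\Lambda|$ are left invariant under $U_\Lambda$. If $\Lambda$ has degree less than $g_0$, then $R_\Lambda=0$.*

*(b) For every $B\ge0$ we have $R_\Lambda\ll|\Lambda|^{-k}\lambda(\Lambda)^B$, uniformly in $h$ and $\Lambda$.*

*(c) For large $B$ we have $\sum_\Lambda\chi(\Lambda)\lambda(\Lambda)^B\ll1$, uniformly in $h$.*

*Proof.* (a) If $\Lambda'\supseteq\Lambda$, then $U_\Lambda\subseteq U_{\Lambda'}$ and $U_\Lambda$ fixes $\Lambda'$ pointwise. Both claims now follow by induction from (2.2) and (2.3).

(b) We use induction on the degree, the case $g=0$ being (2.2). Write $\lambda=\lambda(\Lambda)$, and let $C$ denote constants depending only on $n$ and $k$. By (2.2), $f_\Lambda\ll|\Lambda|^{-k}\lambda^{-C}$. There are $O(\lambda^{-C})$ lattices $\Lambda'$ with $\chi(\Lambda'/\Lambda)=1$, and each has $|\Lambda'|\gg|\Lambda|\lambda^C$. This settles the case $\lambda\ge1/(2n)$.

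Otherwise let $v$ be a shortest vector of $\Lambda^\perp/\Lambda$, and put $\Lambda_1=\Lambda+\mathbb Zv$. For $\Lambda'\supseteq\Lambda_1$ we have $\chi(\Lambda'/\Lambda)=\chi(\Lambda'/\Lambda_1)$. Subtracting (2.3) for $\Lambda_1$ from (2.3) for $\Lambda$ gives
$$R_\Lambda=f_\Lambda-f_{\Lambda_1}-\sum_{\Lambda'\supsetneq\Lambda,\ \Lambda'\not\supseteq\Lambda_1}\chi(\Lambda'/\Lambda)R_{\Lambda'}.$$
Choose $\gamma$ in (2.2) so that $Z_1$ lies in a Siegel set and $v$ is the last basis vector. The last diagonal entry of $\operatorname{Im}Z_1$ is then $\asymp\lambda^{-2}$. Subtracting $f_{\Lambda_1}$ removes the Fourier terms whose last diagonal entry is zero. Hence
$$f_\Lambda-f_{\Lambda_1}\ll|\Lambda|^{-k}\exp(-c\lambda^{-2})$$
for some $c>0$.

In each nonzero term of the sum, $\Lambda'/\Lambda$ is spanned over $\mathbb Q$ by vectors of length at most $n$. Their pairings with $v$ are integers of absolute value less than $1$. So $v$ defines a nonzero vector of $\Lambda'^\perp/\Lambda'$, and $\lambda(\Lambda')\le\lambda$. The induction hypothesis, with a larger $B$, completes the proof.

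(c) It suffices to show that for $0<\lambda\le1$ only $O(\lambda^{-C})$ lattices have $\chi(\Lambda)=1$ and $\lambda(\Lambda)\ge\lambda$. This is clear if $\mathbb Z^{2n}$ has no nonzero vector shorter than $\lambda/(2n)$. If $v$ is a primitive vector that short, the argument above gives $v\in\Lambda^\perp$, and hence $v\in\Lambda$. We then pass to $v^\perp/\mathbb Zv$ and use induction on $n$. $\square$

For $0<c\le\infty$ put $f^{(c)}=\sum_{|\Lambda|<c}\chi(\Lambda)R_\Lambda$.

**Proposition 2.2.** *Let $F$ have rank at least $g_0$, let $T>0$ with $NT$ even, and put $P=Y^{-1}$. Let $s>n+1$, and suppose either that $s=k$, or that $s\ge k$ and $c\le1$. Then*
$$f^{(c)}_T(h)\ll(\det P)^{(s-n-1)/2}\sum_{g=g_0}^n\sum_M(\det M)^{-(s-g-1)/2}.$$
*Here $M$ runs over the primitive rank $g$ sublattices of $P$ with $\min(P/M)\ge1$ and $\det M\le c^2\det P$.*

*Proof.* Evaluate at $\mathbf n(X)h$ and group the terms according to $\Lambda_0=\Lambda\cap(0\oplus\mathbb Z^n)$. The sum of each group has period $N$ in $X$. Suppose $0\ne(0,y)\in\Lambda_0$. Then $\mathbf n(x\,{}^t\!yy)\in U_\Lambda$ for all real $x$. So the sum of the group is constant in the direction ${}^t\!yy$. Since $T[y]\ne0$, its $T$th coefficient vanishes.

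The remaining terms have $\Lambda_0=0$, and each is $O(\chi(\Lambda)|\Lambda|^{-s})$. Let $\Lambda$ have degree $g$, and put $\rho=n-g$. The projection of $\Lambda$ to the first $n$ coordinates has rank $\rho$. Its annihilator $M\subseteq(\mathbb Z^n,P)$ is primitive of rank $g$.

Fix $M$, and change basis so that it is spanned by the last $g$ basis vectors. Then
$$\Lambda\otimes\mathbb Q=\{(x,0,xB_1,xB_2):x\in\mathbb Q^\rho\}$$
with $B_1$ rational symmetric and $B_2\in\mathbb Q^{\rho,g}$. Let $\nu(B)$ be the index in $\mathbb Z^\rho$ of the lattice of those $x$ for which $xB_1$ and $xB_2$ are integral. Let $Y_1$ be the upper left block of $Y$ of size $\rho$, so that $Y_1^{-1}=P/M$.

The projection $\Lambda\to(\mathbb Z^\rho,Y_1)$ is injective and does not increase lengths. The same is true of its adjoint $P/M\to\Lambda^*$. Therefore $|\Lambda|^2\ge\det Y_1=\det M/\det P$, and $\chi(\Lambda)=1$ implies $\min(P/M)\ge1$.

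Having recorded these conditions on $M$, we drop all conditions on $B$. Unfolding the integral part of $B$, and making a translation and a shear, we bound the contribution of $M$ by
$$\sum_{B\bmod1}\nu(B)^{-s}\int\det\big(Y_1+X_1Y_1^{-1}X_1+X_2M\,{}^t\!X_2\big)^{-s/2}dX_1\,dX_2 .$$
Here $X_1$ is real symmetric of size $\rho$ and $X_2\in\mathbb R^{\rho,g}$. By rescaling, the integral equals
$$(\det Y_1)^{(n+1-s)/2}(\det M)^{-\rho/2}\int\det(I+X_1^2)^{-(s-g)/2}dX_1\int\det(I+X_2\,{}^t\!X_2)^{-s/2}dX_2 .$$
Both integrals converge since $s>n$. The factor in front is $(\det P)^{(s-n-1)/2}(\det M)^{-(s-g-1)/2}$.

It remains to sum over $B$. The lattice defining $\nu(B)$ has some index $e$ in the lattice defining $\nu(B_1)$. Given this sublattice, there are at most $(e\nu(B_1))^g$ choices of $B_2$ modulo $1$. So the sum is at most
$$\sum_{B_1\bmod1}\nu(B_1)^{g-s}\cdot\sum_{E\subseteq\mathbb Z^\rho}[\mathbb Z^\rho:E]^{g-s}.$$
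The first factor is Siegel's singular series. Both factors converge because $s-g>\rho+1$. $\square$

**Theorem 2.3.** *Let $F$ have weight $k>n+1$ and rank at least $g_0$, where $0\le g_0\le n$. Put $\eta(g)=g(k-g-1)/2$. For all $T>0$,*
$$a(T)\ll(\det T)^{k-(n+1)/2}\,t^{-\min(\eta(g_0),\eta(n))+\varepsilon}.$$

*Proof.* Take $Y=T^{-1}$, $s=k$ and $c=\infty$ in (2.1) and Proposition 2.2. We get
$$a(T)\ll(\det T)^{k-(n+1)/2}\sum_{g=g_0}^nS_g,\qquad S_g=\sum_{\min(T/M)\ge1}(\det M)^{-(k-g-1)/2}.$$
If $k-g-1>n$, Lemma 6.1(a) gives $S_g\ll t^{-\eta(g)}$.

Otherwise apply Hölder's inequality between the exponent $(n-g)/2+\varepsilon$ of Lemma 6.1(b) and the exponent $n/2+\varepsilon$ of Lemma 6.1(a). The latter receives the weight $(k-n-1-2\varepsilon)/g$, so $S_g\ll t^{-\eta(n)+O(\varepsilon)}$. Since $\eta$ is concave, the theorem follows. $\square$

**Remark.** Theta series in one genus have the same constant terms at all cusps, so $\theta(L)-\theta(\operatorname{gen}L)$ has rank at least $1$. Thus, for rank $2k$ of either parity and for all $T$, the relative error in Siegel's formula is $O(t^{1-k/2+\varepsilon})$ if $2k\ge2n+4$. It is $O(t^{-n/4+\varepsilon})$ if $2k=2n+3$.

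## §3. Averages over the lattices containing $T$, and the optimal error term

From now on $k$ is an integer. Put $V=\mathbb QL$. Let $\mathcal S_g$ be the space of locally constant, compactly supported functions on $V(\mathbb A_f)^g$ that are invariant under the stabilizer of $L$ in $O(V)(\mathbb A_f)$. For $\varphi\in\mathcal S_g$ and $L'=\sigma L$ in the genus, put
$$\theta(L',\varphi;Z)=\sum_{x\in V^g}\varphi(\sigma^{-1}x)\mathrm e\{Q(x)Z\},$$
where $Q(x)$ is the Gram matrix of $x$. For $\gamma\in Sp_g(\mathbb Z)$ we have $\theta(L',\varphi)=\theta(L',\varphi_\gamma)|\gamma$. Here $\varphi_\gamma\in\mathcal S_g$ is given by the Weil representation, and depends only on $\gamma$ modulo a fixed integer.

Let $W_g$ be the span of the functions
$$\psi(L')=\langle\theta(L',\varphi),\Psi\rangle,$$
where $\varphi\in\mathcal S_g$ and $\Psi$ is a cusp form of degree $g$ and weight $k$. When $r^*(\operatorname{gen}L,T)\ne0$, let $\mathcal P_T(\psi)$ be the mean of $\psi(L')$ with weights proportional to $r^*(L',T)/o(L')$.

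**Proposition 3.1.** *Let $\psi\in W_g$.*

*(a) If $g=1$ and $n\le k-3$, then $\mathcal P_T(\psi)\ll t^{-(k-1)/2+\varepsilon}$.*

*(b) If $n\ge k-2$ and $1\le g\le d/2-2$, then $\mathcal P_T(\psi)\ll t^{-g(d/2-g-1)+\varepsilon}\le t^{2-d/2+\varepsilon}$.*

*Proof.* Fix an embedding of $T$ in $V$, with orthogonal complement $W$. By Witt's theorem, $\mathcal P_T$ is a convex combination of Haar averages over orbits $O(W)(\mathbb A_f)\sigma L$ for which $\sigma L\cap\mathbb QT=T$.

Write $\varphi\circ\sigma^{-1}$ as a sum of tensor products with respect to $V=\mathbb QT\perp W$. Since $\dim W=d>2g+2$, the Siegel–Weil formula [19] identifies the average of a theta series of $W$ with an absolutely convergent Eisenstein series. Multiply this by the theta series of $\mathbb QT$, and use the automorphy of the latter. The average of $\theta(L',\varphi)$ over the orbit is then
$$\sum_{\gamma\in\Gamma_\infty\backslash Sp_g(\mathbb Z)}\vartheta_\gamma|_k\gamma,\qquad \vartheta_\gamma(Z)=\sum_{u\in(\mathbb QT)^g}\varphi_\gamma(\sigma^{-1}u)\mathrm e\{Q(u)Z\}.\tag{3.1}$$
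There is an $N$, independent of $T$ and $\sigma$, such that the coefficients of $\vartheta_\gamma$ are supported on $N^{-1}T^g$ and periodic modulo $NT^g$. They are uniformly bounded.

Unfolding expresses the product of (3.1) with $\Psi$ as a bounded number of integrals
$$\iint\vartheta_\gamma(Z)\overline{\Psi'(Z)}(\det Y)^{k-(g+1)/2}\,dX\,d^*Y.\tag{3.2}$$
Here $\Psi'=\Psi|\gamma^{-1}=\sum b(S)\mathrm e\{SZ\}$, and $d^*Y$ is the invariant measure. The variable $X$ runs modulo $N$, and $Y$ runs modulo a fixed subgroup of finite index in $GL_g(\mathbb Z)$. By Lemma 6.2 and the rapid decay of cusp forms,
$$\vartheta_\gamma(Z)\Psi'(Z)\ll(\det Y)^{-n/4-k/2}\tag{3.3}$$
uniformly in $T$. Since $d>2g+2$, the same lemma justifies the unfolding.

(a) Integrate term by term and use Deligne's bound $b(S)\ll S^{(k-1)/2+\varepsilon}$. Then (3.2) is
$$\ll\sum_{0\ne u\in T}Q(u)^{-(k-1)/2+\varepsilon}.$$
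Since $k-1>n$, Lemma 6.1(a) gives the claim.

(b) Put $\delta=t^{-2g}$. By (3.3), the region $\det Y\le\delta$ contributes $O(\delta^{d/4-(g+1)/2})$, which is $O(t^{-g(d/2-g-1)})$.

On the remaining region, first integrate over $X$ and use Hecke's bound $b(S)\ll(\det S)^{k/2}$. Insert the factor $(\det Y/\delta)^\alpha\ge1$, where $\alpha=(n-k+g+1)/2+\varepsilon>0$, and extend the integral to all $Y$. By Lemma 6.1(a), the result is
$$\ll\delta^{-\alpha}\sum_{M\subseteq T,\ \operatorname{rank}M=g}(\det M)^{-n/2-\varepsilon}\ll t^{2g\alpha-gn/2}.$$
This is the asserted bound. $\square$

For a function $\psi$ on the genus, put $\Theta(\psi)=\sum_{L'}\overline{\psi(L')}\,\theta(L')/o(L')$, a form of degree $n$.

**Proposition 3.2.** *Let $1\le g_0\le n$ and $g_0<k$. There are $\psi_g\in W_g$ and a form $F$ of rank at least $g_0$ such that*
$$\theta(L)-\theta(\operatorname{gen}L)=\sum_{1\le g<g_0}\Theta(\psi_g)+F.$$

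*Proof.* Give the functions on the genus the inner product with weights $1/o(L')$. The left side is $\Theta(\psi)$ for some $\psi$ orthogonal to the constants. Each $W_g$ with $1\le g<g_0$ is also orthogonal to the constants, since the genus average of $\theta(L',\varphi)$ is an Eisenstein series. Write $\psi=\sum\psi_g+\psi'$ with $\psi'$ orthogonal to these $W_g$.

We claim that for $g<g_0$ and $\varphi\in\mathcal S_g$ the form
$$\Psi=\sum_{L'}\overline{\psi'(L')}\,\theta(L',\varphi)/o(L')$$
vanishes. For $g=0$ this says that $\psi'$ is orthogonal to the constants. For $g>0$, each $\Phi(\Psi|\gamma)$ is a sum of the same kind in degree $g-1$. By induction $\Psi$ is a cusp form. Orthogonality to $W_g$ now gives $\langle\Psi,\Psi\rangle=0$.

Thus $F=\Theta(\psi')$ satisfies $\Phi^{n-g_0+1}(F|\gamma)=0$ for all $\gamma$, as required. $\square$

Every representation of $T$ extends to a primitive representation of a unique even overlattice $T'$. So the $T$th coefficient of $\Theta(\psi)$ is a constant multiple of
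$$\sum_{T'\supseteq T}r^*(\operatorname{gen}L,T')\,\overline{\mathcal P_{T'}(\psi)}.\tag{3.4}$$

**Theorem 3.3.** *Let $L$ have rank $2k$ and let $n\le k-3$. Then (1.1) holds for every positive definite $T$ of rank $n$.*

*Proof.* For $n=1$ this is Deligne's theorem, so let $n\ge2$. By the lower bound recalled in §1, it suffices to prove
$$r(L,T)-r(\operatorname{gen}L,T)\ll(\det T)^{(d-1)/2}t^{-(k-1)/2+\varepsilon}.$$
Apply Proposition 3.2 with $g_0=2$. Since $k\ge n+3\ge5$, we have
$$\eta(n)\ge\eta(2)=k-3\ge(k-1)/2.$$
So Theorem 2.3 gives the required bound for $F$.

Theorem 2.3 with $g_0=0$ gives $r^*(\operatorname{gen}L,T')\ll(\det T')^{(d-1)/2}(\min T')^\varepsilon$. By (3.4) and Proposition 3.1(a), the coefficient of $\Theta(\psi_1)$ is therefore
$$\ll(\det T)^{(d-1)/2}\sum_{T'\supseteq T}[T':T]^{1-d}(\min T')^{-(k-1)/2+\varepsilon}.$$
Lemma 6.3, with $r=k$ and $s=d-1\ge k+2$, finishes the proof. $\square$

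## §4. The error term past $n=k$

When $k\le n+1$, Hecke's bound for cusp forms is no smaller than the main term. So we need cancellation in the Fourier integral. The next proposition provides it for any bounded function.

**Proposition 4.1.** *Let $T$ be an even matrix of size $n\ge2$ with $T\asymp tI$, and put $j=\lfloor n/2\rfloor$. Let $\beta$ be a measurable function on $\Gamma(N)\backslash Sp_n(\mathbb R)$ with $|\beta|\le1$. There is an $h$ with $Y\asymp t^{-1}I$ such that*
$$\beta_T(h)\ll t^{-j(j+1)/12+\varepsilon}.$$
*The constants do not depend on $\beta$.*

*Proof.* Put $l=n-j$, and let $M$ be the upper left block of $T$ of size $l$. Let $\mathcal N$ be the unipotent radical of the parabolic subgroup with Levi factor $GL_l\times Sp_j$. Its elements are
$$\mathbf n\begin{pmatrix}X_1&\mu\\{}^t\!\mu&0\end{pmatrix}m(y),\qquad \mu,y\in\mathbb R^{l,j},$$
where $m(y)$ comes from the unipotent element of $GL_n$ with off-diagonal block $y$. The group $Sp_j(\mathbb R)$ fixes the center $\{\mu=y=0\}$ and acts on $(y,\mu)$ by matrix multiplication. On the commutator of $(y,\mu)$ and $(y',\mu')$, the central character $\mathrm e\{MX_1\}$ takes the value
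$$\exp\big(\pm2\pi i\operatorname{Tr}({}^t\!\mu My'-{}^t\!\mu'My)\big).\tag{4.1}$$

Let $\mathcal H$ be the subspace of $L^2((\mathcal N\cap\Gamma(N))\backslash\mathcal N)$ with this central character. The principal congruence subgroup $\Gamma_j(N)$ of $Sp_j(\mathbb Z)$ acts on $\mathcal H$ by conjugation, through a unitary representation $\rho$.

By (4.1), the abelian group
$$\mathcal A=\{X_1=0,\ y=0,\ \mu\in M^{-1}\mathbb Z^{l,j}\}$$
acts on $\mathcal H$ by left translation, through a finite quotient. Let $\Pi$ be the projection onto its eigenspace for the character $\mathrm e\{TX\}$.

We first estimate $\|\Pi\rho(\delta)\Pi\|$ for $\delta\in\Gamma_j(N)$ with lower left block $C$. The operator $\Pi'=\rho(\delta)^{-1}\Pi\rho(\delta)$ is an average of elements $w$ of a conjugate of $\mathcal A$, weighted by a character. We have $\Pi w\Pi=0$ unless $w$ commutes with $\mathcal A$ on $\mathcal H$.

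Put $A=M^{-1}\mathbb Z^l/\mathbb Z^l$. By (4.1), the proportion of such $w$ is the proportion of $A^j$ annihilated by $C$. If the nonzero elementary divisors of $C$ are $c_1,\dots,c_z$, it follows that
$$\|\Pi\rho(\delta)\Pi\|^2=\|\Pi\Pi'\Pi\|\le(c_1\cdots c_z)^l(\det M)^{-z}.\tag{4.2}$$

Write $a=\operatorname{diag}(t^{-1/2}I,t^{1/2}I)=a_la_j$, with $a_l\in GL_l(\mathbb R)$ and $a_j\in Sp_j(\mathbb R)$. For $g\in Sp_j(\mathbb R)$, let $\xi(g)$ be the projection to $\mathcal H$ of the function $w\mapsto\beta(wga_l)$. Then $\|\xi(g)\|\le1$, and $\xi(\gamma g)=\rho(\gamma)\xi(g)$ for $\gamma\in\Gamma_j(N)$.

In the integral defining $\beta_T$, the integration over $X_1$ and $\mu$ factors through $\Pi\xi$. Apply Cauchy's inequality and then average over $y$. For $b\in Sp_j(\mathbb R)$ this gives
$$\operatorname*{mean}_{y\bmod N}|\beta_T(m(y)ab)|^2\le\operatorname*{mean}_{x\bmod N}\|\Pi\xi(\mathbf n(x)a_jb)\|^2,\tag{4.3}$$
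where $x$ is symmetric of size $j$.

Let $\Omega$ consist of those $b$ in a small fixed neighborhood of the identity whose lower left block has norm at most $t^{-2/3}$. Its volume is $\asymp t^{-j(j+1)/3}$. Put
$$\mathcal U=\{\mathbf n(x)a_jb:\ x\text{ real symmetric},\ b\in\Omega\}.$$
For any $g$, the set of $x$ with $g\in\mathbf n(x)a_j\Omega$ has measure $O(t^{-j(j+1)/2})$. Hence the mean of (4.3) over $\Omega$ is
$$\ll t^{-j(j+1)/6}\int_{\Gamma_j(N)\backslash Sp_j(\mathbb R)}\ \sum_{\gamma g\in\mathcal U}\|\Pi\rho(\gamma)\xi(g)\|^2\,dg,\tag{4.4}$$
where $\gamma\in\Gamma_j(N)$ runs modulo translations on the left. By Schur's test, the inner sum is at most
$$\max_\gamma\sum_{\gamma'}\|\Pi\rho(\gamma'\gamma^{-1})\Pi\|.$$

Write $\gamma g=\mathbf n(x)a_jb$ and $\gamma'g=\mathbf n(x')a_jb'$. Then
$$\gamma'\gamma^{-1}=\mathbf n(x')a_jb'b^{-1}a_j^{-1}\mathbf n(-x)$$
has lower blocks $C=O(t^{1/3})$ and $D=-Cx+O(1)$. So for fixed $\gamma$, each $C$ arises from $O(1)$ cosets $\gamma'$.

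If $C$ has rank $z$, then $c_1\cdots c_z\ll t^{z/3}$, and (4.2) bounds the corresponding norm by $O(t^{-zl/3})$. By Katznelson [10], there are $O(R^{jz}\log R)$ integral $j\times j$ matrices of rank $z$ and norm at most $R$, for $R\ge2$. Since $j\le l$, the inner sum in (4.4) is $O(\log t)$. Some $h=m(y)ab$ therefore has the required properties. $\square$

**Theorem 4.2.** *There is a $k_0$ with the following property. Let $L$ have rank $2k$, where $k\ge k_0$ and $k-2\le n\le1.01k$. Suppose that $\det T\ll t^n$ and that $T^*/T$ can be generated by $d-3$ elements. Then*
$$r(L,T)-r(\operatorname{gen}L,T)\ll(\det T)^{(d-1)/2}\,t^{2-d/2+\varepsilon}.$$
*In particular, if $T$ is primitively represented by $L$ everywhere locally, the relative error is $O(t^{2-d/2+\varepsilon})$.*

*Proof.* We may assume $T$ is reduced, so that $T\asymp tI$. Apply Proposition 3.2 with $g_0=\lfloor d/2\rfloor-1$. The coefficients of the $\Theta(\psi_g)$ satisfy the stated bound by (1.2), (3.4), Proposition 3.1(b), and Lemma 6.3 with $r=d-3$ and $s=d-1$.

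For the remaining form $F$ we use the notation of §2. Put $H=t^{n/80}$ and write $f=f^{(1/H)}+f'$. Both summands are invariant under $\Gamma(N)$. By Proposition 2.1(b) and (c), $f'\ll H^k$. Proposition 4.1 supplies an $h$ with $Y\asymp t^{-1}I$ and
$$f'_T(h)\ll H^kt^{-(n^2-1)/48+\varepsilon}\ll t^{-0.006n^2},$$
provided $k_0$ is large.

At the same $h$, Proposition 2.2 with $s=n+2$ and Lemma 6.1(a) give
$$f^{(1/H)}_T(h)\ll t^{n/2}\sum_{g\ge g_0}\ \sum_{\det M\ll t^n/H^2}(\det M)^{(g-1)/2-n/2}\ll H^{1-g_0}t^\varepsilon .$$
For large $k$ we have $g_0-1>0.48n$, so this too is $O(t^{-0.006n^2})$.

By (2.1), the $T$th coefficient of $F$ is $O(t^{nk/2-0.006n^2})$. Since $n-k\le n/101$, for large $k$ we have
$$n(n+1-k)/2+d/2\le0.006n^2.$$
So that coefficient is $O((\det T)^{(d-1)/2}t^{-d/2})$. The last assertion of the theorem follows from (1.2). $\square$

## §5. Lower bounds for the error term

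We first show that Theorem 3.3 has the best exponent, and that its range is best possible up to three values of $n$.

**Theorem 5.1.** *Let $k\ge3$ and $n<2k$. Suppose that $r(L,a_0)\ne r(\operatorname{gen}L,a_0)$ for some number $a_0$. If*
$$r(L,T)=r(\operatorname{gen}L,T)\big(1+O(t^{-\alpha})\big)$$
*for all positive definite $T$ of rank $n$, then $\alpha\le\frac12\min(k-1,\ 2k-n-1)$.*

*Proof.* Fix positive integers $a$ and $q$. Sum $r(L',T)$ over all positive definite $T$ such that $T_{11}=\min T=a$ and such that $q\mid T_{1i}$ and $T_{ii}\le R$ for $i>1$.

For fixed $x_1$ of norm $a$, the conditions $T>0$ and $\min T=a$ exclude a set of tuples $(x_2,\dots,x_n)$ of density zero. Indeed, an excluded tuple is linearly dependent modulo $\mathbb Qx_1+\mathbb Qv$, for one of the finitely many $v\in L'$ with $Q(v)<a$. As $R\to\infty$, the sum is therefore $(c\,w(L')+o(1))R^{k(n-1)}$. Here $c>0$ is independent of $L'$, and
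$$w(L')=\sum_{Q(x)=a}\big[L':\{y:B(x,y)\equiv0\bmod q\}\big]^{1-n},$$
with $B$ the bilinear form of $L'$. The hypothesis thus implies
$$w(L)-w(\operatorname{gen}L)\ll a^{-\alpha}w(\operatorname{gen}L).$$

For $q=1$, this says that the coefficients of a nonzero cusp form of weight $k$ are $O(a^{k-1-\alpha})$. Rankin's mean square theorem gives $\alpha\le(k-1)/2$.

If $n>k$, take $q=p$ a large prime and $a=a_0p^2$. Then
$$w(L')=p^{1-n}r(L',a)+(1-p^{1-n})r(L',a_0).$$
By Deligne's bound, $w(L)-w(\operatorname{gen}L)$ tends to $r(L,a_0)-r(\operatorname{gen}L,a_0)\ne0$. Also $w(\operatorname{gen}L)\ll p^{2k-n-1}$. Hence $2\alpha\le2k-n-1$. $\square$

The second obstruction above comes from imprimitive vectors. The next theorem shows that counting only primitive representations does not restore (1.1).

**Theorem 5.2.** *Suppose $4\mid k$, $8\mid n$ and $k+16\le n\le(4k-16)/3$. There are an even unimodular lattice $L$ of rank $2k$ and a sequence of lattices $T$, with $t\to\infty$, $\det T\asymp t^n$ and $T^*/T$ generated by $d-8$ elements, such that*
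$$|r^*(L,T)-r^*(\operatorname{gen}L,T)|\gg t^{-d/2}\,r^*(\operatorname{gen}L,T)>0.$$
*The same assertion holds with $r$ in place of $r^*$.*

*Proof.* Put $\kappa=d/2$. Since $80\le n\le2(d-8)$, we can write $n/2=k_1+k_2$ with $4\mid k_i$ and $8\le k_i\le\kappa-4$.

Let $T_i$ be even unimodular of rank $2k_i$. Take $T$ to have Gram matrix $p_1T_1\perp p_2T_2$, where $p_1\asymp p_2$ are distinct primes. Then $t\asymp p_1$, and $T^*/T$ has at most $d-8$ generators. An even lattice whose discriminant group has fewer than $d$ generators embeds primitively in some even unimodular lattice of rank $2k$ [16]. So $r^*(\operatorname{gen}L,T)>0$.

Let $f_0=\sum c(a)e^{2\pi iaz}$ be a normalized cuspidal eigenform of level one and weight $k$. Put $\psi(L')=\langle\theta(L'),f_0\rangle$, using theta series of degree one. This function has genus average zero. For the first assertion it is therefore enough to find a sequence with $|\mathcal P_T(\psi)|\gg t^{-\kappa}$.

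Average (3.1) over the genera of $T_1$ and $T_2$. The average of $\mathcal P_T(\psi)$ is $\langle G,f_0\rangle$, where
$$G=\sum_{\gamma\in\Gamma_\infty\backslash SL_2(\mathbb Z)}\big(E_{k_1}(p_1z)E_{k_2}(p_2z)-1\big)\big|_k\gamma$$
and $E_m$ is the Eisenstein series with constant term $1$. We compute the limit of $p_1^\kappa G$ as $p_2/p_1\to\xi>0$ and $p_i\to u_i\in\widehat{\mathbb Z}^\times$. The prime number theorem in progressions provides such sequences for all $\xi,u_1,u_2$. Since $G$ lies in a finite dimensional space of cusp forms, we may work at a fixed $z$.

*The limit.* Put $\mathfrak L=\mathbb Zz+\mathbb Z$, with determinant form $[\ ,\ ]$. The cosets $\gamma$ correspond to primitive vectors $w\in\mathfrak L$ up to sign, and
$$E_{k_i}(p_i\gamma z)=w^{k_i}\sum_vv^{-k_i}.$$
Here $v$ runs, up to sign, over the primitive vectors of the lattice $\{v\in\mathfrak L:p_i\mid[w,v]\}$. If $v_i$ is a shortest vector of this lattice, the sum is $O(|v_i|^{-k_i})$.

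The terms of $G$ with $|w|\le t^{1/2-\varepsilon}$ are negligible by the Fourier expansion. For $t^{1/2-\varepsilon}<|w|\le Ct^{1/2}$ we have $|v_i|\gg t^{1/2-\varepsilon}$. These terms contribute $O(t^{1-k/2+O(\varepsilon)})=o(t^{-\kappa})$. So does the summand $-1$ for larger $w$.

Now let $|w|>Ct^{1/2}$, with $C$ large. Then $v_i$ is primitive in $\mathfrak L$, and $[w,v_i]=s_ip_i$ with $s_i\ne0$. If $v_1=\pm v_2=v$, then $p_1p_2\mid[w,v]$. Such terms contribute
$$\ll\sum_v|v|^{-k_1-k_2-1}(t^2/|v|)^{1-\kappa}\ll t^{2-2\kappa}=o(t^{-\kappa}).$$
Otherwise put $\Delta=[v_2,v_1]\ne0$. Then
$$w=(s_1p_1v_2-s_2p_2v_1)/\Delta,\qquad |w|\gg t|s_i|/|v_i|\quad(i=1,2).$$
Choose $\kappa_1+\kappa_2=\kappa$ with $2\le\kappa_i\le k_i-3$. The term of $p_1^\kappa G$ attached to $(v_1,v_2,s_1,s_2)$ is
$$\ll\prod_i|v_i|^{\kappa_i-k_i}|s_i|^{-\kappa_i},$$
which is summable. So dominated convergence applies.

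For large $t$, a fixed quadruple occurs exactly when the displayed $w$ is a primitive vector of $\mathfrak L$. The sum over $v$ then tends to $v_i^{-k_i}$. Allowing all $w\in\mathfrak L$ multiplies the limit by $\zeta(\kappa)$. Thus
$$\zeta(\kappa)\lim p_1^\kappa G=\sum\Delta^\kappa(s_1v_2-\xi s_2v_1)^{-\kappa}v_1^{-k_1}v_2^{-k_2}.\tag{5.1}$$
The sum is over independent primitive $v_1,v_2$, each up to sign, and over $s_1\ge1$, $s_2\ne0$, subject to
$$s_1u_1v_2\equiv s_2u_2v_1\pmod\Delta.$$

*Nonvanishing.* Suppose (5.1) is orthogonal to $f_0$ for all $\xi,u_1,u_2$. Average over the $u_i$. The congruence is replaced by its probability $\omega(\Delta,s_1,s_2)$. This equals $1/\phi(|\Delta|/e)$ if $(s_1,\Delta)=(s_2,\Delta)=e$, where $\phi$ is Euler's function, and it is zero otherwise. In particular $\omega\,\phi(|\Delta|)\le s_1$.

Summing over $v_1$ last exhibits the average as the Poincaré series of
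$$\sum_{\Delta,s_1\ge1}\ \sum_{s_2\ne0}\omega\,s_1^{-\kappa}\Delta^{-k_2}\sum_{(b,\Delta)=1}\Big(z+\frac b\Delta-\frac{\xi s_2}{s_1\Delta}\Big)^{-\kappa}\Big(z+\frac b\Delta\Big)^{-k_2}.$$
Up to a nonzero constant,
$$(z-y)^{-\kappa}z^{-k_2}=\int_0^1x^{\kappa-1}(1-x)^{k_2-1}(z-xy)^{-\kappa-k_2}dx .$$
Use this identity and the Lipschitz formula, and then unfold against $f_0$. Our supposition becomes
$$\sum_{a,\Delta,s_1,s_2\ge1}c(a)a^{-k_1}\,\omega\,c_\Delta(a)\,s_1^{-\kappa}\Delta^{-k_2}\,J\Big(\frac{\xi as_2}{s_1\Delta}\Big)=0\qquad(\xi>0),$$
where $c_\Delta$ is Ramanujan's sum and
$$J(y)=\int_0^1x^{\kappa-1}(1-x)^{k_2-1}\cos(2\pi xy)\,dx\ll\min(1,y^{-k_2}).$$

Take the Mellin transform in $\xi$ on the line $\operatorname{Re}s=k_2-4$. We obtain the Mellin transform of $J$, which is not identically zero, multiplied by
$$\sum_{a,\Delta,s_1,s_2\ge1}c(a)a^{-k_1-s}\,\omega\,c_\Delta(a)\,\Delta^{s-k_2}s_1^{s-\kappa}s_2^{-s}.$$
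We have $|c(a)|\le\tau(a)a^{(k-1)/2}$, where $\tau$ is the divisor function, and $\omega|c_\Delta(a)|\le s_1$. Since $n\ge k+16$, each term has absolute value at most $\tau(a)(a\Delta s_1s_2)^{-4}$. These majorants sum to $\zeta(4)^5<2$, and the first term of the series equals $1$. So the series has no zero on this line, a contradiction.

Hence $|\mathcal P_T(\psi)|\gg t^{-\kappa}$ along some sequence. Passing to a subsequence on which the same $L$ works proves the assertion for $r^*$.

For $r$, use (3.4). Apply (1.2), Proposition 3.1(b), and Lemma 6.3 with $r=d-8$, $s=d-1$, $\alpha=\kappa-5$ and $q\asymp t$. The terms $T'\ne T$ contribute $O(r^*(\operatorname{gen}L,T)\,t^{-\kappa-1+\varepsilon})$. The same lemma with $\alpha=0$ shows that $r(\operatorname{gen}L,T)\sim r^*(\operatorname{gen}L,T)$. The assertion for $r$ follows. $\square$

**Remark.** When $k\ge k_0$ and $n\le1.01k$, these $T$ satisfy the hypotheses of Theorem 4.2. So for even unimodular lattices with $8\mid n$ and $k+16\le n\le1.01k$, the best exponent in that theorem lies between $d/2-2$ and $d/2$.

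## §6. Lemmas on lattices

**Lemma 6.1.** *Let $T$ be a positive definite real lattice of rank $n$ and minimum $t\gg1$. Let $M$ run over its sublattices of rank $g$.*

*(a) If $s>n/2$, then $\sum_M(\det M)^{-s}\ll t^{-gs}$.*

*(b) If $s>(n-g)/2$, then the sum of $(\det M)^{-s}$ over primitive $M$ with $\min(T/M)\ge1$ is $O(1)$.*

*Proof.* (a) In a reduced basis $T\gg tI$. Koecher's zeta function of $I$ converges for $s>n/2$.

(b) We use induction on $n$, the cases $g=0$ and $g=n$ being clear. Let $T_0$ be spanned by the first $n-1$ vectors of a reduced basis, and let $t_n$ be the norm of the last vector. The induction hypothesis handles those $M$ contained in $T_0$.

For any other $M$, the lattice $M_0=M\cap T_0$ has rank $g-1$. The map $T_0/M_0\to T/M$ is injective and does not increase norms, so $\min(T_0/M_0)\ge1$. Let $v\in T/M_0$ generate $M/M_0$. Then
$$\det M=Q(v)\det M_0,\qquad Q(v)\gg t_n,\qquad \det(T/M_0)=Q(v)\det(T/M)\gg Q(v).$$
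The lattice $T/M_0$ is generated by vectors of norm $O(t_n)$. So for fixed $M_0$, the number of possible $v$ with $Q(v)\asymp R$ is
$$\ll R^{(n-g+1)/2}\det(T/M_0)^{-1/2}\ll R^{(n-g)/2}.$$
Thus $\sum_vQ(v)^{-s}\ll1$. Now apply the induction hypothesis to the sum over $M_0$. $\square$

**Lemma 6.2.** *Let $T$ be integral of rank $n$. Let $Z=X+iY$ have degree $g$, and let $\lambda$ be the shortest nonzero length in $\mathbb Z^{2g}$ for the metric defined by $Z$. Uniformly in $T$ and in $u_0\in(\mathbb RT)^g$,*
$$(\det Y)^{n/4}\sum_{u\in u_0+T^g}\mathrm e\{Q(u)Z\}\ll\lambda^{-C},$$
*where $C$ depends only on $n$ and $g$.*

*Proof.* The sum is a Riemann theta function with characteristics at the point $T\otimes Z$. Move this point into Siegel's fundamental domain, where such functions are bounded, and use the transformation law (compare [14]). This gives
$$(\det T)^{g/4}(\det Y)^{n/4}\Big|\sum_u\mathrm e\{Q(u)Z\}\Big|\ll\max_E|E|^{-1/2}.$$
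Here $E$ runs over the Lagrangian sublattices of $T^g\oplus(T^*)^g$, inside $\mathbb RT\otimes\mathbb R^{2g}$ with the tensor product metric.

Declare a reduced basis of $\mathbb Z^{2g}$ to be orthonormal. This changes covolumes by a factor at most $O(\lambda^{-C})$. The lattice $D=T\otimes\mathbb Z^{2g}$ is now integral, and $E\subseteq D^*$.

Put $i=[E:E\cap D]$. Then $i\le(\det T)^g$. Also $i\le|E\cap D|^2$, since $E\subseteq(E\cap D)^*$. Hence
$$|E|=|E\cap D|/i\ge i^{-1/2}\ge(\det T)^{-g/2}.$$
The powers of $\det T$ cancel, and the lemma follows. $\square$

**Lemma 6.3.** *Let $T$ be integral of minimum $t$, and suppose $T^*/T$ can be generated by $r$ elements. Suppose every prime dividing $\det T$ is at least $q\ge1$. If $s>r+1$ and $0\le\alpha<r/2$, then*
$$\sum_{T'\supsetneq T}[T':T]^{-s}(\min T')^{-\alpha}\ll q^{r+1-s}t^{-\alpha},$$
*where $T'$ runs over integral overlattices.*

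*Proof.* A finite abelian group with $r$ generators has $O(c^r)$ subgroups of order $c$. This handles those $T'$ with $\min T'\ge t$. It also shows that if $v\in T^*$ has order $e$ modulo $T$, then
$$\sum_{T'\ni v}[T':T]^{-s}\ll e^{-s}.$$
The remaining terms therefore contribute
$$\ll\sum_{e\ge q}e^{-s}\sum_{v\in T_e,\ 0<Q(v)<t}Q(v)^{-\alpha},\qquad T_e=T^*\cap e^{-1}T.$$

Let $R\le t$, and suppose the vectors of $T_e$ of norm at most $R$ generate a lattice $E$ of rank $z\ge1$. Then $e^2R\ge t$. Moreover $[E:E\cap T]\le e^{\min(z,r)}$ and $|E\cap T|\gg t^{z/2}$. So the number of these vectors is
$$\ll R^{z/2}|E|^{-1}\ll(R/t)^{z/2}e^{\min(z,r)}\le(e^2R/t)^{r/2}.$$
Since $\alpha<r/2$, dyadic summation bounds the inner sum by $O(e^rt^{-\alpha})$. Summing over $e$ completes the proof. $\square$
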